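# Semistable reduction for algebraic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth projective surface over a complete discretely valued field, with perfect residue field of characteristic $p>5$, has a projective strictly semistable model after a finite extension. In every residue characteristic we prove locally stable reduction for surface pairs. Both results hold in equal and in mixed characteristic. They supply the hypothesis under which Kulikov models of K3 surfaces, and the properness of the moduli of stable surfaces over $\mathbb Z[1/30]$, were previously known.

## 1. Introduction

Let $K$ be a complete discretely valued field with algebraically closed residue field $k$ of characteristic $p>0$. The field $K$ may have characteristic $0$ or $p$. A *model* of a projective surface $X/K$ is a normal flat projective $\mathcal O_K$-scheme $\mathcal X$ with generic fibre $X$. We write $\mathcal X_0$ for its special fibre, and $\mathcal D$ for the closure of a divisor $D\subset X$. The model is *strictly semistable* if it is regular and $\mathcal X_0$ is a reduced simple normal crossings (snc) divisor.

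### Previous results

The semistable reduction conjecture predicts that such a model exists after a finite extension of $K$. It is known in residue characteristic $0$ [KKMS] and for curves [DM]. De Jong [dJ] proved it after replacing $X$ by a generically finite cover. For surfaces, Cossart and Piltant [CP] construct regular models, whose special fibres may be non-reduced. Saito [Sa] treats surfaces fibred in curves when $p$ is large compared with the genus.

Maulik [Mau] used Saito's theorem for K3 surfaces of degree $2d$ with $p>2d+4$, and assumed the conjecture for smaller $p$. The good reduction criterion for K3 surfaces of [LM] rests on a similar assumption. The properness of the moduli stack of stable surfaces over $\mathbb Z[1/30]$ was proved in [Po, ABP] assuming the weaker *locally stable* reduction conjecture.

### New results

**Theorem 1.** *Let $p>5$, let $X$ be a smooth projective surface over $K$, and let $\mathcal Z$ be a model of $X$. After a finite extension of $K$, the surface $X$ has a strictly semistable model dominating $\mathcal Z$.*

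**Theorem 2.** *Let $p$ be any prime. Let $X$ be a smooth projective surface over $K$, let $D$ be a geometrically snc divisor, and let $\mathcal Z$ be a model. After a finite extension of $K$ there is a model $\mathcal Y\to\mathcal Z$ such that $\mathcal Y_0$ is reduced, $(\mathcal Y,\mathcal D+\mathcal Y_0)$ is log canonical (lc), and $K_{\mathcal Y}+\mathcal D$ is nef over $\mathcal Z$. These properties persist under every further finite extension.*

Section 8 deduces, for $p>5$, stable reduction of lc surface pairs and the existence of Kulikov models. It also extends Theorem 1 to perfect residue fields. We do not prove Theorem 1 for $p=2,3,5$. We give no bound on the degree of the extension, and we allow it to be inseparable.

### The method

Over each finite extension $K'$ we take a minimal model for the *reduced* special fibre. It defines a norm on a fixed graded ring of twisted pluricanonical forms. These norms increase with $K'$, and wild ramification could a priori make them increase forever.

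Boundedness of log surfaces shows that each norm is computed by boundedly many valuations of bounded complexity. Hence the limit norm is computed by divisorial valuations over a large valued field. Model completeness of algebraically closed valued fields brings these valuations down to a finite extension, so the norms stabilize. This gives Theorem 2. Theorem 1 then follows from a local analysis.

The two norms on forms that we use are due to Mustaţă–Nicaise [MN] and Temkin [Te], who compared them by means of the log different. Diagonalizing a definable norm by transfer is an idea from [HHM]. The local classification follows [KSB, Ka1].

## 2. Quoted results

We use the terminology of [Ko1]. Extending $K$, we assume that $X$ is geometrically connected and that the components of $D$ are smooth. On a model put $B_{\mathcal X}=\mathcal D+(\mathcal X_0)_{\rm red}$. The *standard coefficients* are $1$ and the numbers $1-1/n$.

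**(Q1) Threefolds.** Every model is dominated by a regular model on which $B$ is snc [CP, CJS, KW]. If $K_{\mathcal W}+B_{\mathcal W}$ is $\mathbb Q$-Cartier on a model $\mathcal W$, there is a model $\mathcal X\to\mathcal W$ with $(\mathcal X,B_{\mathcal X})$ dlt and $K_{\mathcal X}+B_{\mathcal X}$ nef over $\mathcal W$. This *dlt modification* exists for every $p$ [Ko2]. For $p>5$ it can be chosen $\mathbb Q$-factorial, and the minimal model program holds for $\mathbb Q$-factorial dlt pairs [BMP].

**(Q2) Surfaces.** For a projective lc surface pair $(Y,\Delta)$ over $k$, each negative extremal ray contains a curve $C$ with $-(K_Y+\Delta)\cdot C\le4$. If $K_Y+\Delta$ is nef, it is semiample [Ta1].

Fix a set of rational coefficients satisfying the descending chain condition (DCC), and consider such pairs with $K_Y+\Delta$ ample. Their volumes satisfy the DCC. For each fixed volume, a fixed multiple of $K_Y+\Delta$ is very ample. This is Alexeev's theorem, valid in every characteristic [Al], [HK, Theorems 1 and 2].

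**(Q3) Depth.** Let $p>5$. On a three-dimensional dlt pair over $\mathcal O_K$, the sheaf of every $\mathbb Q$-Cartier Weil divisor is Cohen–Macaulay. The lc centres are the strata of the reduced boundary, and they are normal [BK].

**(Q4) Valued fields.** A rational function field with the Gauss valuation over an algebraically closed valued field is defectless [Ku]. An extension of algebraically closed nontrivially valued fields is elementary: a first-order statement with parameters in the smaller field holds in one if and only if it holds in the other [Ro]. We call this *transfer*.

**(Q5) Toroidal reduction.** Suppose a model is log smooth over $\mathcal O_K$ for the log structure of its special fibre. After a finite extension, it is dominated by a strictly semistable model [KKMS, Ni], [Sa, §1].

## 3. Norms on pluricanonical forms

Fix an algebraically closed, spherically complete extension $\Omega\supset\bar K$ with value group $\mathbb R_{>0}$ and residue field $k$. Every ultrametric norm on a finite-dimensional $\Omega$-space has an orthonormal basis. Any two such norms have a common orthogonal basis.

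Let $E$ be $\bar K$ or $\Omega$. A *divisorial point over $E$* is an absolute value on $E(X)$, extending that of $E$, whose residue field has transcendence degree $2$ over $k$.

A *chart* consists of generators $a,b,c$ of $E(X)$ and an irreducible relation $P(a,b,c)=0$. We require that $P$ have coefficients in $\mathcal O_E$, that $P(0)=0$, and that $|\partial_cP(0)|=1$. Solving for $c$ gives a power series $c\in\mathcal O_E[[a,b]]$. For a polynomial $G(a,b,c)$, let $|G|$ be the supremum of the absolute values of its Taylor coefficients in $a,b$.

*This supremum is attained in a degree bounded in terms of $\deg P$ and $\deg G$.* Indeed, the Taylor coefficients are universal linear forms in the coefficients of $G$. They are defined over the Noetherian ring generated by the coefficients of $P$ and by $\partial_cP(0)^{-1}$, so finitely many of them generate the rest. Since $k[[a,b]]$ is a domain, $|\cdot|$ is multiplicative. It defines a divisorial point.

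**Lemma 3.1.** *Every divisorial point comes from a chart. A divisorial point over $\bar K$ has a unique extension to $\Omega(X)$ compatible with the absolute value of $\Omega$, and this is given by the same chart.*

*Proof.* Given a point $v$, choose $a,b$ whose residues form a separating transcendence basis. By (Q4), $v$ is unramified over the Gauss valuation of $E(a,b)$.

By approximation, choose a primitive element $c$ whose residue at $v$ is a nonzero primitive element, and whose residues at the other extensions of the Gauss valuation are zero. Clear denominators in its minimal polynomial and scale it to have Gauss norm $1$. The residue of $c$ at $v$ is a simple root of the reduction. Translating by a lift of a general point of the corresponding component gives a chart.

By Hensel's lemma, an extension of the Gauss valuation is determined by this simple factor. So the chart defines $v$. The same argument gives uniqueness over $\Omega$, because $\Omega$ also has residue field $k$. ∎

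We call the points defined over $\bar K$ *algebraic*.

**The Kähler norm.** For a divisorial point $v$ with a chart, define a norm on rational $m$-canonical forms by $|g\,(da\wedge db)^m|_v=|g|_v$. The derivations $\partial_a,\partial_b$ do not increase $|\cdot|_v$. Therefore
$$|\sigma|_v=\min_{f,g}\left|\frac{\sigma}{(d\log f\wedge d\log g)^m}\right|_v,\tag{1}$$
where $f,g\in E(X)$ and $df\wedge dg\ne0$. In particular, the norm does not depend on the chart.

**The weight norm.** Let $w$ be algebraic and let $K'/K$ be finite. The restriction of $w$ to $K'(X)$ is the valuation of a component $Y$ of the special fibre of some model $\mathcal X/\mathcal O_{K'}$. Define $|\cdot|_{K',w}$ by giving norm $1$ to a generator of
$$\omega_{\mathcal X/\mathcal O_{K'}}\big((\mathcal X_0)_{\rm red}-\mathcal X_0\big)$$
at the generic point of $Y$.

**Lemma 3.2.** *Let $\sigma\neq0$ be a pluricanonical form of positive degree.*

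1. *If $K''/K'$ is finite and normal, then $|\sigma|_{K',w}\le|\sigma|_{K'',w}$.*
2. *We have $|\sigma|_{K',w}\le|\sigma|_w$. Equality holds if $Y$ has multiplicity one, in particular if $w$ has a chart over $K'$.*
3. *Let $\pi$ be a uniformizer of $K'$. If $|\pi/g^p-1|_w<1$ for some $g\in K'(X)$, then $|\sigma|_{K',w}<|\sigma|_w$.*

*Proof.* Choose $a,b\in K'(X)$ with algebraically independent residues. After a small perturbation they form a separating transcendence basis over $K'$. Let $F/F_0$ be the completion of $K'(X)/K'(a,b)$ at $w$, and let $\mathfrak d$ be its different.

The unit ball of the weight norm is $\mathfrak d^{-1}\mathfrak m_F^{-1}\mathfrak m_{F_0}\,da\wedge db$. An element $y$ lies in $\mathfrak d^{-1}\mathfrak m_F^{-1}\mathfrak m_{F_0}$ exactly when $\operatorname{Tr}(y\mathfrak m_F)\subset\mathfrak m_{F_0}$, that is, when $|\operatorname{Tr}(yz)|\le|z|$ for all $z$. Thus the weight norm is an operator norm:
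$$|da\wedge db|_{K',w}=\|\operatorname{Tr}_{F/F_0}\|.$$

After base change to $K''$, the trace is the sum of the traces of the factors of $F\otimes_{K'}K''$. These factors are conjugate, so their traces have equal norms. The ultrametric inequality gives assertion 1.

If $Y$ has multiplicity one, the model is smooth at its generic point. Étale coordinates there show that the two norms agree. This situation holds over a sufficiently large normal extension, so assertion 1 gives assertion 2.

For assertion 3, take $K''$ containing $\varpi=\pi^{1/p}$. Then $|\varpi-g|<|\varpi|$ in every factor. Choose $y\in F$ realizing the norm of the trace. Since $|\varpi|\notin|F_0|$,
$$|\operatorname{Tr}((\varpi-g)y)|=|\varpi\operatorname{Tr}y-\operatorname{Tr}(gy)|\ge|\varpi|\,|\operatorname{Tr}y|.$$
So the norm of the trace increases strictly. ∎

## 4. Models of bounded complexity

Replace $\mathcal Z$ by a regular model on which $B$ is snc. Embed it in a projective space with coordinates $z_0,\dots,z_l$, and put $\mathcal A=\mathcal O(1)$ and $A=\mathcal A|_X$. In this section and the next, $K'$ ranges over the finite normal extensions of $K$.

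On the normalized base change of $\mathcal Z$ to $K'$, the divisor $K+B$ differs from the pullback of $K_{\mathcal Z}+\mathcal D$ by an $\operatorname{Aut}(K'/K)$-invariant vertical divisor. Such a divisor is the pullback of a $\mathbb Q$-divisor on $\mathcal Z$, so it is $\mathbb Q$-Cartier. Choose a dlt modification $\mathcal X=\mathcal X_{K'}$ by (Q1), taking it $\mathbb Q$-factorial if $p>5$. Put
$$\mathcal L=K_{\mathcal X/\mathcal O_{K'}}+B_{\mathcal X}-\mathcal X_0+5\mathcal A,\qquad L=K_X+D+5A.$$

Let $Y$ be the normalization of a component of $\mathcal X_0$. Adjunction gives $\mathcal L|_Y=K_Y+\Delta_Y+5\mathcal A|_Y$, where $(Y,\Delta_Y)$ is lc with standard coefficients [Ko1, 3.35–3.36, 4.8]. The divisor $K_Y+\Delta_Y$ is nonnegative on curves of $\mathcal A$-degree zero. By (Q2), $\mathcal L-\mathcal A$ is nef. Hence $\mathcal L$ is nef and $L$ is ample.

Put $R_m=H^0(X_\Omega,mL)$ for $m\geq1$. Regard $s\in R_m$ as a pluricanonical form with values in $A^{5m}$, and give $A$ the norm defined by $\mathcal A$. This defines $|s|_v$ and $|s|_{K',w}$. There is also the model norm $|s|_{\mathcal L,w}$, for which local generators of Cartier multiples of $\mathcal L$ have norm $1$. All three norms are multiplicative. Log canonicity says that
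$$|s|_{K',w}\le|s|_{\mathcal L,w},\tag{2}$$
with equality at lc places, in particular at components of $\mathcal X_0$.

**Definability.** Say that a chart has degree at most $d$ if $P$, and the rational formulas relating $a,b,c$ to the $z_j$ in both directions, have degree at most $d$. These are first-order conditions on the coefficients.

For such a chart, $s/((da\wedge db)^mz_j^{5m})$ is a ratio of polynomials in $a,b,c$ whose degrees are bounded in terms of $d$ and $m$. Its norm is computed from boundedly many Taylor coefficients. So *for fixed $d$ and $m$, the norm $|s|_v$ is a function of the chart and of $s$ that is definable over $\bar K$.* At a fixed algebraic point, the other two norms differ from it by constants in $|\bar K^\times|$, so they are definable too.

Let $\Sigma_{K'}$ be the finite set of algebraic points lying over components $Y$ with $\mathcal L^2\cdot Y>0$. Define
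$$\|s\|_{K'}=\max_{w\in\Sigma_{K'}}|s|_{K',w}.$$

In the next two proofs, choose $K''/K'$ over which all points lying over components of $\mathcal X_0$ have charts. The normalized base change $\mathcal Y$ of $\mathcal X$ to $K''$ has reduced special fibre, whose components correspond to these points. It remains normal under further base change.

**Lemma 4.1.** *For every algebraic $w$ and every $s\in R_m$, we have $|s|_{\mathcal L,w}\le\|s\|_{K'}$.*

*Proof.* By transfer, it suffices to treat sections defined over $\bar K$. By normality, $|s|_{\mathcal L,w}$ is at most the maximum of the model norms at the components of $\mathcal Y_0$. Choose a minimal set of components that computes this maximum for all $s$.

For a component $Y$ in this set, some section $t$ has larger norm at $Y$ than at the other members. For any $s\ne0$, the maximum for $st^n$ is then attained at $Y$ when $n$ is large. Hence every nonzero function on $Y$ is the restriction of a ratio of two integral sections of a Cartier multiple of $\mathcal L$, neither vanishing on $Y$. So $\mathcal L|_Y$ is big, and $Y$ gives a point of $\Sigma_{K'}$. ∎

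**Lemma 4.2.** *There are integers $r$ and $N$, independent of $K'$, such that $\#\Sigma_{K'}\le r$ and the following holds. For each $w\in\Sigma_{K'}$ there are $s_0,s_1,s_2\in R_N$, of equal norm at $w$, such that $s_1/s_0$ and $s_2/s_0$ have algebraically independent residues.*

*Proof.* **Step 1: writing $5\mathcal A$ as a boundary.** Let $Y$ be a normalized component of $\mathcal X_0$ on which $\mathcal L$ is big. A base point free net in $|\mathcal A|$ on $\mathcal Z_0$ defines $\varphi:Y\to\mathbb P^2$. Let $H$ be the pullback of a general line. It avoids the singular points of $Y$ and of $\operatorname{Supp}\Delta_Y$, and
$$H^2\le\mathcal L\cdot H\le L\cdot A.$$
We claim that the multiplicities of $H$ at points, and its local intersection numbers with $\operatorname{Supp}\Delta_Y$, are bounded by an integer $M$ independent of $K'$.

If $H^2>0$, then $\varphi$ is finite near $H$ and has degree $H^2$. Intersecting $H$ with the pullback of a second line bounds its multiplicities by $H^2$. A general line is transverse to the image of each boundary curve $C$, so the local intersection numbers are at most $\deg(C/\varphi(C))\le H^2$.

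If $H^2=0$ and $H\ne0$, then $H$ is a sum of general fibres $\Gamma$ of the Stein factorization, counted with multiplicity. These fibres are integral, and
$$0<\mathcal L\cdot\Gamma=2p_a(\Gamma)-2+\Delta_Y\cdot\Gamma.$$
Since the coefficients are standard, this number is at least $1/42$. The bound on $\mathcal L\cdot H$ therefore bounds the number of fibres, $p_a(\Gamma)$ and $\Delta_Y\cdot\Gamma$. The claim follows.

For general $H_1,\dots,H_{10M}$, no point lies on three of the curves $\operatorname{Supp}\Delta_Y,H_1,\dots,H_{10M}$. The pair
$$\Big(Y,\ \Delta_Y+\frac1{2M}\sum_j H_j\Big)$$
is lc, by the multiplicity bound away from $\Delta_Y$ and by inversion of adjunction along it. Its coefficients lie in a fixed DCC set, and its log canonical divisor is $\mathcal L|_Y$.

**Step 2: uniform positivity.** Write $\mathcal X_0=\sum m_iY_i$. Then
$$\sum_i m_i\,(\mathcal L^2\cdot Y_i)=L^2.$$
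By (Q2), the positive numbers $\mathcal L^2\cdot Y_i$ lie in a fixed DCC set. The displayed equation then confines them to a fixed finite set.

Apply (Q2) to the ample models of these pairs. We obtain $\varepsilon>0$, independent of $K'$, such that on each big component $\mathcal L^2\ge\varepsilon$, and $\mathcal L\cdot\Gamma\ge\varepsilon$ for every curve $\Gamma$ meeting a suitable dense open subset. By the projection formula, the same bounds hold on the components of $\mathcal Y_0$ above it. In particular, $\#\Sigma_{K'}\le L^2/\varepsilon$.

**Step 3: counting sections.** Choose $N$ with $h:=h^0(NL)-1>NL^2/\varepsilon$. Let $Y\subset\mathcal Y_0$ correspond to $w\in\Sigma_{K'}$. It has multiplicity one. So $H^0(X_{K''},NL)$ has a basis $s_0,\dots,s_h$, of equal norms at $w$, such that the residues of the $s_j/s_0$ are linearly independent over $k$. They define a nondegenerate rational map $Y\dashrightarrow\mathbb P^h$.

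Shrink the open subset of Step 2 to an open $Y^\circ$ along which $\mathcal Y$ is smooth and which misses the closure of $\operatorname{div}(s_0)$. Suppose the image of the map is a curve. It has degree at least $h$, so a general hyperplane cuts out at least $h$ distinct curves on $Y^\circ$.

Lift the hyperplane to a section $s=\sum c_js_j$. These curves lie in the special fibre of the closure of $\operatorname{div}(s)$. That closure is flat, of $\mathcal L$-degree $NL^2$. Since $\mathcal L$ is nef, $h\varepsilon\le NL^2$, a contradiction. So the image is a surface, and two of the ratios have independent residues. ∎

## 5. Stabilization and the proof of Theorem 2

Put $\|s\|=\sup_w|s|_w$, where $w$ ranges over the algebraic points.

**Proposition 5.1.** *For all sufficiently large $K'$, we have $\|\cdot\|_{K'}=\|\cdot\|$ on every $R_m$.*

*Proof.* **Step 1: the supremum is finite.** By linearity we may assume that $s\neq0$ is defined over $\bar K$. Near any point of $X_{\bar K}$, choose coordinates $f,g$ with $D\subset\{fg=0\}$, and a nonvanishing $z_j$. The function
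$$F=s\big/\big((d\log f\wedge d\log g)^mz_j^{5m}\big)$$
is regular there. By (1), $|s|_w\le|F|_w$ for all $w$.

Take finitely many such functions $F_i$, with at least one regular at each point. The elements $1/F_i$ generate the unit ideal in the $\bar K$-algebra they generate. Otherwise some valuation trivial on $\bar K$ would give every $F_i$ a pole, which is impossible at its centre on $X$. An expression for $1$ in this ideal bounds $\min_i|F_i|_w$ independently of $w$.

**Step 2: uniform convergence.** By Lemma 3.2, inequality (2) and Lemma 4.1, the norms $\|\cdot\|_{K'}$ increase with $K'$ and have supremum $\|\cdot\|$. The induced norms on $\det R_m$ therefore converge. A common orthogonal basis shows that the ratio of two such norms is at most the ratio of their determinant norms. So for each $m$ and each $\lambda>1$,
$$\|\cdot\|\le\lambda\|\cdot\|_{K'}\quad\text{on }R_m\text{, for all large }K'.\tag{3}$$

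**Step 3: limit valuations.** List $\Sigma_{K'}$ as $w_{K',1},\dots,w_{K',r}$, allowing repetitions. Take an ultrafilter on the set of fields $K'$ that contains all its tails, and put
$$\nu_i(s)=\lim_{K'}|s|_{K',w_{K',i}}.$$
The $\nu_i$ are multiplicative seminorms whose maximum is $\|\cdot\|$. Choose a minimal set $I$ with $\|\cdot\|=\max_{i\in I}\nu_i$ in all degrees.

Fix $i\in I$ and write $\nu=\nu_i$. By minimality, there are a section $t$ and a number $0<\theta<1$ with $\nu(t)=1$ and $\nu_j(t)\le\theta$ for the other $j\in I$.

Suppose $\nu(s)=0$ with $s\ne0$. Then $|s|_w|t|_w^n\le\|st^n\|\le\|s\|\theta^n$ for every $n$ and every algebraic $w$. This forces $\|t\|\le\theta$, a contradiction. So $\nu$ is a norm on each $R_m$. Since norms on $R_m$ are equivalent,
$$\nu(s)=\|st^n\|\quad\text{for all }s\in R_m\text{ and }n\ge n_0(m).\tag{4}$$

Define an absolute value $v_i$ on $\Omega(X)$ by $|s/s'|_{v_i}=\nu(s)/\nu(s')$. It is the pointwise limit of the $w_{K',i}$.

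**Step 4: approximation in one degree.** We claim that for each $m$ and $\lambda>1$ there are $K'$, a point $w\in\Sigma_{K'}$ and a constant $c>0$ with
$$\lambda^{-1}\nu\le c\,|\cdot|_{K',w}\le\nu\quad\text{on }R_m.\tag{5}$$

Take $n$ as in (4), and put $c=|t^n|_{K',w}$. The upper bound follows from (4). Suppose the lower bound fails for every $w_{K',j}$. Choose $s_j\in R_m$ with $\nu(s_j)=1$ and $|s_jt^n|_{K',w_{K',j}}<\lambda^{-1}$. The product $u=\prod_{j=1}^r(s_jt^n)$ satisfies $\|u\|=1$ and $\|u\|_{K'}<\lambda^{-1}$. Its degree does not depend on $K'$, so this contradicts (3) for large $K'$.

**Step 5: $v_i$ is divisorial.** Fix $j\ge1$ and put $q=\binom{j+2}2$. Consider the matrix of the multiplication map $\operatorname{Sym}^jR_N\to R_{jN}$ with respect to $\nu$-orthonormal bases. Its entries are integral.

Apply (5) with $m=jN$, and put $\mu(s)=c^{\deg(s)/m}|s|_{K',w}$. Then $\mu\le\nu$ on $R_{jN}$. Taking $j$-th powers shows that $\nu\le\lambda^{1/j}\mu$ on $R_N$.

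Normalize the three sections of Lemma 4.2 to have $\mu$-norm $1$. Their $q$ monomials of degree $j$ are $\mu$-orthonormal in $R_{jN}$, so their exterior product has $\nu$-norm at least $1$. In $\operatorname{Sym}^jR_N$, each monomial has $\nu$-norm at most $\lambda$. Hence the matrix has a $q\times q$ minor of absolute value at least $\lambda^{-q}$.

The matrix does not depend on $\lambda$. Letting $\lambda$ tend to $1$, we find that its reduction has rank at least $q$. Let $e_0,\dots,e_h$ be the orthonormal basis of $R_N$. We have shown that the polynomials of degree at most $j$ in the residues of the $e_a/e_0$ span a space of dimension at least $\binom{j+2}2$, for every $j$. So two of these residues are algebraically independent, and $v_i$ is divisorial over $\Omega$.

Now fix $f,g$ in (1) and pass to the limit along the $w_{K',i}$, using Lemma 3.2(2). Minimizing over $f,g$ gives
$$\nu_i(s)\le|s|_{v_i}.\tag{6}$$

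**Step 6: the limit norm is definable.** Choose $d$ such that each $v_i$, $i\in I$, has a chart of degree at most $d$. Fix $m$ and $\lambda\in|\bar K^\times|$ with $\lambda>1$, and choose $K'$ as in (3). Consider the statement

> $|s|_v\le\lambda\|s\|_{K'}$ for all sections $s$ of $mL$ and all charts $v$ of degree at most $d$.

It is first-order and holds over $\bar K$, so it holds over $\Omega$. Letting $\lambda$ tend to $1$ and using (6), we obtain
$$\|s\|=\max_{i\in I}|s|_{v_i}=\max\{|s|_v:\ v\text{ a chart over }\Omega\text{ of degree}\le d\}.\tag{7}$$
Thus $\|\cdot\|$ on $R_m$ is definable over $\bar K$.

**Step 7: descent.** Being an orthonormal basis for $\|\cdot\|$ is now a first-order condition over $\bar K$. Such a basis exists over $\Omega$. By transfer, $R_m$ has an orthonormal basis defined over $\bar K$. The two fields have the same residue field, so every section of norm $1$ is at distance less than $1$ from a section defined over $\bar K$.

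Apply this to the sections $e_at^n$, with $e_a$ as in Step 5 and $n$ as in (4). The residues of their ratios at $v_i$ do not change. So $v_i$ restricts to a divisorial point over $\bar K$, and it is algebraic by Lemma 3.1.

Take $K'$ over which every $v_i$ has a chart. By (7), Lemma 3.2(2), inequality (2) and Lemma 4.1,
$$\|s\|=\max_{i\in I}|s|_{K',v_i}\le\|s\|_{K'}\le\|s\|.\qquad∎$$

**Proof of Theorem 2.** Fix $K'$ as in Proposition 5.1 and put $\mathcal X=\mathcal X_{K'}$. We claim that for every algebraic $w$,
$$|\cdot|_{K',w}\le|\cdot|_w\le|\cdot|_{\mathcal L,w}.\tag{8}$$

Only the second inequality is new. On $R_m$ we have $|\cdot|_w=\rho^m|\cdot|_{\mathcal L,w}$ for a constant $\rho$. Write $\mathcal L\sim_{\mathbb Q}\mathcal H+\mathcal E$ with $\mathcal H$ ample and $\mathcal E$ effective. For each $n\ge1$, the divisor $(n-1)\mathcal L+\mathcal H$ is ample. So for sufficiently divisible $M$ there is $s\in H^0(\mathcal X,Mn\mathcal L)$ with $|s|_{\mathcal L,w}=\gamma^M$, where $\gamma>0$ depends only on $\mathcal E$ and $w$. Then
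$$\rho^{Mn}\gamma^M=|s|_w\le\|s\|=\|s\|_{K'}\le1.$$
Letting $n$ grow gives $\rho\le1$, which proves (8).

Let $K''/K'$ be any finite extension for which the normalized base change $\mathcal Y$ has reduced special fibre. Such extensions exist by Lemma 3.1, and every further extension has the same property.

At the components of $\mathcal Y_0$, the three norms in (8) agree by (2). They also agree with $|\cdot|_{K'',w}$ by Lemma 3.2(2). Therefore $K_{\mathcal Y/\mathcal O_{K''}}+\mathcal D$ is the pullback of $K_{\mathcal X/\mathcal O_{K'}}+B_{\mathcal X}-\mathcal X_0$. In particular, it is $\mathbb Q$-Cartier and nef over $\mathcal Z$.

For every algebraic $w$ we have $|\cdot|_{K'',w}\le|\cdot|_w\le|\cdot|_{\mathcal L,w}$. This says that every vertical divisor over $(\mathcal Y,\mathcal D+\mathcal Y_0)$ has nonnegative log discrepancy. The same holds for horizontal divisors because $(X,D)$ is snc. ∎

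## 6. The singularities when $p>5$

Assume now that $p>5$ and $D=0$. Rename $K'$ as $K$, so that $\mathcal X$ is a $\mathbb Q$-factorial dlt model satisfying (8). Write $\mathcal X_0=\sum m_iY_i$, and let $\pi$ be a uniformizer.

At an lc place the norms in (8) agree. Lemma 3.2(3) therefore has two consequences.

* At the generic point of $Y_i$, write $\pi=ux^{m_i}$ with $u$ a unit. Then either $p\nmid m_i$, or $\bar u$ is not a $p$-th power. In both cases $k(Y_i)[T]/(T^{m_i}-\bar u)$ is reduced.
* At a triple point, the three multiplicities are not all divisible by $p$, as one sees by applying the lemma to the blow-up of the point. So $\mathcal X$ is log smooth there.

Let $e=\operatorname{lcm}(m_i)$ and $\varpi=\pi^{1/e}$. Let $\mathcal Y$ be the normalized base change to $K(\varpi)$. Then
$$\mathcal O_{\mathcal Y}=\bigoplus_{j=0}^{e-1}\mathcal O_{\mathcal X}\big(\lfloor j\mathcal X_0/e\rfloor\big)\varpi^j.\tag{9}$$
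Indeed, the right side is $S_2$, and its reduction modulo $\varpi$ at the generic point of $Y_i$ is the reduced algebra above. So it is normal with reduced special fibre. By Section 5, $(\mathcal Y,\mathcal Y_0)$ is lc. Hence $\mathcal Y$ is klt.

The next lemma prevents the wild part of this base change from creating strictly lc surface singularities.

**Lemma 6.1.** *Let $T\to S$ be a finite purely inseparable morphism of normal surfaces over $k$. Let $C\subset S$ be a reduced curve, possibly empty, with reduced preimage $C'$. If $(S,C)$ is plt and $(T,C')$ is lc, then $(T,C')$ is plt.*

*Proof.* Suppose not. Since $C'$ is unibranch, a dlt modification $\tilde T\to T$ has exceptional curves $E'_j$ over a non-plt point. The corresponding normal model $\tilde S\to S$ has exceptional curves $E_j$, and $\tilde T\to\tilde S$ is finite and purely inseparable. Put $E'=\sum E'_j$ and $E=\sum E_j$, and use the same letters for strict transforms. Adjunction gives
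$$0=(K_{\tilde T}+C'+E')\cdot E'_j=2g_j-2+\sum_P d'_P,$$
$$(K_{\tilde S}+C+E)\cdot E_j=2g_j-2+\sum_P d_P.$$
Here $g_j$ is the common geometric genus, and $d_P,d'_P$ are the coefficients of the differents [Ko1, 3.35, 4.4]. We show that $d_P\ge d'_P$.

If $(\tilde S,C+E)$ is not plt at $P$, then $d_P\ge1$. Otherwise only one boundary curve passes through $P$. Then $d_P=1-1/n$ and $d'_P=1-1/n'$, where $n,n'$ are the local Cartier indices of $E_j,E'_j$. The first equation forces $n'\in\{1,2,3,4,6\}$. The pullback of $E_j$ is a $p$-power multiple of $E'_j$, so $n'$ divides $n$. Thus $d_P\ge d'_P$.

Hence $K_{\tilde S}+C+E$ is nef over $S$. Since $(S,C)$ is plt, it is numerically equivalent over $S$ to $\sum a_jE_j$ with all $a_j>0$. This contradicts negative definiteness. ∎

Write $\mathcal O$ for the base ring of $\mathcal Y$, and $\mathfrak m$ for its maximal ideal.

**Proposition 6.2.** *At each closed point, $\mathcal Y$ has one of the following forms.*

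**(I)** *It is log smooth.*

**(II)** *It is formally $\{xy=b\}/\mu_n$ in coordinates $x,y,z$. Here $0\neq b\in\mathfrak m$, the action is diagonal, and $xy$ is invariant.*

**(III)** *It is formally $\{F=0\}/\mu_r$. Here $F=f+\sum c_\alpha M_\alpha$, the $c_\alpha\in\mathfrak m$ are not all zero, and $f$ and the monomials $M_\alpha$ are as follows.*

| Type | $f$ | $M_\alpha$ |
|---|---|---|
| $A_n$ | $xy-z^{n+1}$ | $z^j\ (j\le n)$ |
| $D_n$ | $x^2+y^2z+z^{n-1}$ | $y,\ z^j\ (j\le n-2)$ |
| $E_6$ | $x^2+y^3+z^4$ | $z^j,\ yz^j\ (j\le2)$ |
| $E_7$ | $x^2+y^3+yz^3$ | $y,\ yz,\ z^j\ (j\le4)$ |
| $E_8$ | $x^2+y^3+z^5$ | $z^j,\ yz^j\ (j\le3)$ |
| $T_d$ | $xy-z^{dr}$ | $z^{jr}\ (j<d)$ |

*In the first five rows $r=1$. In the last row $r>1$, and $\mu_r$ has weights $(a,-a,1)$ with $a$ prime to $r$.*

*Proof.* Points over triple points of $\mathcal X$ have form (I), since normalized base change preserves log smoothness. Let $P$ be a point lying over one or two components of $\mathcal X_0$.

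**The special fibre.** Write $e=qe'$, with $q$ a power of $p$ and $p\nmid e'$. Let $\mathcal X_1$ be the normalized base change by $\pi^{1/e'}$, and let $S_i\subset\mathcal X_1$ be the reduced preimage of $Y_i$.

The cover $\mathcal X_1\to\mathcal X$ is Galois of order prime to $p$, and crepant for the reduced fibres. Its lc centres are therefore the components of the preimages of the strata [Ko1, 2.42–2.43]. In particular $(\mathcal X_1,S_i)$ is plt, and $S_i$ is normal by (Q3). Near the image of $P$, let $C$ be the intersection of the two surfaces $S_i$, or the empty set if there is only one. By adjunction, $(S_i,C)$ is plt.

By (9), the $q$-th power of every function on $\mathcal Y_0$ comes from $\mathcal X_1$. So $\mathcal Y_0\to\bigcup S_i$ is a universal homeomorphism. The surface $\mathcal Y_0$ is $S_2$ by (Q3), and has only nodes in codimension one [Ko1, 2.31]. Since $p\ne2$, a node has two geometric branches. Thus the nodes lie exactly over $C$. By adjunction and Lemma 6.1, the normalized branches of $\mathcal Y_0$, with their conductors, are plt at $P$.

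**The index-one cover.** Let $r$ be the index of $K_{\mathcal Y}$ at $P$, and let $\mathcal Y^\sharp$ be the index-one cover of the completion. The group scheme $\mu_r$ acts freely outside the closed point. The reflexive powers of $\omega_{\mathcal Y}$ are Cohen–Macaulay by (Q3), so they restrict to the reflexive powers of $\omega_{\mathcal Y_0}$. Hence $\mathcal Y^\sharp_0$ is an index-one cover of $\mathcal Y_0$.

If there is one branch, this cover is smooth or a rational double point [Ka2]. If there are two, each branch is a cyclic quotient singularity whose index-one cover is smooth, with smooth conductor [Ka1, §3]. The two indices agree, because both are determined by the different on the double curve. So the cover of $\mathcal Y_0$ is $\{xy=0\}$.

In all cases, $\mathcal Y^\sharp=\operatorname{Spec}\mathcal O[[x,y,z]]/(F)$, with a diagonal action and a semi-invariant $F$.

**Two branches.** The equivariant Morse lemma gives $F=xy-b\,g(z)$, with $0\ne b\in\mathfrak m$ and $g\not\equiv0\bmod\mathfrak m$. The component $\{x=\varpi=0\}$ is the preimage of a $\mathbb Q$-Cartier divisor on $\mathcal X$, so it is the zero set of one function. If $g$ were not a unit, the surface $\{y=g=0\}$ would meet this component in a single point, contradicting Krull's theorem. So $g$ is a unit, and we get form (II).

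**One branch, $r=1$.** A smooth point has form (I). For $p>5$, the rational double points have the equations in the table [Ar], and the listed monomials span their Tjurina algebras. Versality gives form (III). Some $c_\alpha$ is nonzero because $X$ is smooth.

**One branch, $r>1$.** The section $x=y=z=0$ is fixed, so it does not lie in $\mathcal Y^\sharp$. Thus $F(0)\ne0$, and $F$ is invariant. Every weight is prime to $r$, since otherwise a nontrivial subgroup would have a fixed locus of positive dimension. So $F$ has no linear terms.

If $r>2$, its quadratic part modulo $\mathfrak m$ contains no squares, so we may assume it contains $xy$. If $r=2$, then $F$ is even. A rational double point without cubic terms has a quadratic part of rank at least $2$. In either case, the equivariant Morse lemma and Weierstrass preparation give type $T_d$. ∎

## 7. Proof of Theorem 1

Forms (I)–(III) are preserved by finite base change. We remove the points of form (III), and then those of form (II). Each modification blows up an ideal primary to a closed point. It can therefore be constructed on the completion, and it preserves projectivity and the generic fibre.

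### Removing form (III)

Well-order the types by
$$A_1<A_2<\cdots<D_4<D_5<\cdots<E_6<E_7<E_8<T_1<T_2<\cdots.$$
We replace a point of form (III) by points of forms (I) and (II), and finitely many points of smaller type.

In type $A_n$, first extend $K$ and translate $z$ so that the polynomial in $z$ has the root $0$. In every type, give $x,y,z$ positive integer weights for which $f$ is homogeneous. In type $T_d$, use the weights $(a,dr-a,1)$ with $0<a<r$. Then $\deg f-\deg M_\alpha=rj_\alpha$ for integers $j_\alpha>0$.

After extending $K$, choose $b$ with $|b|=\max_\alpha|c_\alpha|^{1/j_\alpha}$, and put $c'_\alpha=c_\alpha/b^{j_\alpha}$. These elements are integral, and at least one is a unit. Put
$$V=\operatorname{Spec}\mathcal O[x,y,z,\sigma,\tau]\Big/\Big(\sigma\tau-b,\ \ f+\sum c'_\alpha\sigma^{j_\alpha}M_\alpha\Big).$$
Let $\mathbb G_m$ act with the chosen weights on $x,y,z$, and with weights $r,-r$ on $\sigma,\tau$. The affine quotient of $V$ is $\{F=0\}/\mu_r$. The quotient of $V\setminus\{x=y=z=\sigma=0\}$ is a weighted blow-up of its closed point. It is normal with reduced special fibre, because $V$ is.

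Consider an exceptional point with $\sigma=\tau=0$. The surface $\{f=0\}$ is smooth away from the origin, so $V$ is smooth over $\mathcal O[\sigma,\tau]/(\sigma\tau-b)$ at this point. Let $n$ be the greatest common divisor of the weights of its nonzero coordinates. Choose a Laurent monomial $u$ of weight $n$ in these coordinates. It restricts to a coordinate on the orbit $\mathbb G_m/\mu_n$. So the slice $\{u=1\}$ is smooth of relative dimension one over $\mathcal O[\sigma,\tau]/(\sigma\tau-b)$. Its quotient by $\mu_n$ has form (II).

The other exceptional points lie in the chart $\sigma\ne0$, which is
$$\Big\{f+\sum c'_\alpha M_\alpha=0\Big\}\Big/\mu_r.$$
Before taking the quotient, the special fibre degenerates to $\{f=0\}$ by scaling, so it has only rational double points. We check that the types decrease.

* **Type $A_n$.** The reduced polynomial has the root $0$ and a nonzero root. All its roots have multiplicity at most $n$.
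* **Type $D_n$.** Write the reduced equation as $x^2+y^2z+z^{n-1}+cy+\beta(z)$. Double points of the branch curve give type $A$. A triple point must be the origin, and requires $c=0$. Then $\beta\ne0$, so the type is $D_j$ with $j<n$.
* **Type $E_n$.** Write the reduced equation as $x^2+y^3+\alpha(z)y+\beta(z)$. A point of the same or larger type, at $z=z_0$, requires $(\alpha,\beta)$ to equal $(0,(z-z_0)^4)$, $((z-z_0)^3,0)$ or $(0,(z-z_0)^5)$, for $n=6,7,8$ respectively. The second-highest coefficient vanishes and $p>5$, so $z_0=0$. Then no $c'_\alpha$ is a unit, a contradiction.
* **Type $T_d$.** The origin, if present, has type $T_j$ with $j<d$. Other points with $z=0$ are smooth. Where $z\neq0$, the quotient has an equation $x'y'=h(w)$ with $w=z^r$, so its singularities have type $A$.

The process therefore terminates with a model having only forms (I) and (II).

### Removing form (II)

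A point of form (II) is formally the origin of a toric $\mathcal O$-scheme, on which a uniformizer is a primitive character $\chi$. Its cone is simplicial, with two vertical rays and one horizontal ray, the latter corresponding to $z=0$.

Since the special fibre is reduced, $\chi$ takes the value $1$ on the primitive vertical generators. It takes the value $0$ on the horizontal generator. So both two-dimensional faces containing the horizontal ray are regular. In particular, the model is log smooth at all nearby points other than the origin, and only finitely many points need treatment.

Star-subdivide the cone at an interior lattice point. Then apply the usual toric resolution algorithm to the cones containing the horizontal ray. All new rays are interior, because the boundary faces of these cones are already regular. The resulting projective subdivision is the blow-up of a monomial ideal primary to the origin.

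The new toric scheme is log smooth for its full toric boundary, since $\chi$ is primitive. Wherever the horizontal divisor occurs, the cone is regular and $\chi$ does not involve the horizontal coordinate. We may therefore drop that divisor from the log structure and keep log smoothness. By Artin approximation, this description holds étale locally on our model.

We now have a model dominating $\mathcal Z$ that is log smooth for the log structure of its special fibre. Theorem 1 follows from (Q5). ∎

## 8. Consequences

**Other base fields.** Theorem 1 also holds over any excellent Henselian discrete valuation ring with perfect residue field of characteristic $p>5$. This includes the integers of a $p$-adic field.

To see this, apply the theorem over the completed maximal unramified extension. Every finite extension of that field comes from a finite extension of the original field. By Artin–Greenberg approximation, the model, together with its map to $\mathcal Z$ and the identification of its generic fibre, can be approximated over a finite extension of the original field. Strict semistability depends only on the model modulo the square of the maximal ideal, so it is preserved.

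**Corollary 3 (stable reduction).** *Let $p>5$. Let $(X,\Delta)$ be a projective, geometrically lc surface pair over $K$ with rational coefficients and $K_X+\Delta$ ample. After a finite extension, $X$ has a model $\mathcal Y$ such that $\mathcal Y_0$ is reduced, $(\mathcal Y,\bar\Delta+\mathcal Y_0)$ is lc, and $K_{\mathcal Y}+\bar\Delta$ is ample.*

*Proof.* After extending $K$, take a geometric log resolution $\tilde X\to X$. Let $\Theta$ be the strict transform of $\Delta$ plus the reduced exceptional divisor, and put $D=\lceil\Theta\rceil$. Section 5 gives a $\mathbb Q$-factorial dlt model $\mathcal X$ of $(\tilde X,D)$, with a crepant lc normalized base change $\mathcal Y'$ whose special fibre is reduced. These properties persist when $D$ is lowered to $\Theta$.

Run the minimal model program for $K_{\mathcal X}+\bar\Theta+(\mathcal X_0)_{\rm red}$ over the base. On the resulting model this divisor is nef, and it is semiample on the generic fibre. The reduced special fibre is a semi-log canonical surface pair by (Q3) and adjunction, so the divisor is semiample there too [Ta2]. It is therefore semiample, by [CT] in equal characteristic and [Wi] in mixed characteristic.

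The ample model $\mathcal X^c$ has generic fibre $X$. The map $\mathcal X\dashrightarrow\mathcal X^c$ extracts no divisors. On a common model, the pullbacks of the two log canonical divisors differ by an effective divisor exceptional over $\mathcal X^c$. Both facts persist after normalized base change. So the normalized base change of $\mathcal X^c$ inherits a reduced special fibre and log canonicity from $\mathcal Y'$. ∎

Apply Corollary 3 to the components of the normalization of a stable surface, with their conductors. This is the step for which locally stable reduction is assumed in [Po, ABP]. Combined with the gluing and depth theorems of those papers, it shows that **the moduli stack of stable surfaces of fixed volume is proper over $\mathbb Z[1/30]$.**

**Corollary 4 (K3 surfaces).** *Let $X$ be a K3 surface over a complete discretely valued field with perfect residue field of characteristic $p>5$. Then $X$ has a Kulikov model, as an algebraic space, after a finite extension. If its $\ell$-adic $H^2$ is unramified for some $\ell\ne p$, then $X$ has a smooth proper model, as an algebraic space, after a finite unramified extension.*

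*Proof.* Following [Mau, §4], Liedtke and Matsumoto show that a semistable model yields a Kulikov model when $p>3$ [LM, §3]. The existence of the latter is the assumption $(\star)$ of their good reduction criterion. Theorem 1 provides the semistable model. ∎

## References

- [Al] V. Alexeev, *Boundedness and $K^2$ for log surfaces*, Internat. J. Math. 5 (1994).
- [Ar] M. Artin, *Coverings of the rational double points in characteristic $p$*, in Complex Analysis and Algebraic Geometry (1977).
- [ABP] E. Arvidsson, F. Bernasconi, Zs. Patakfalvi, *On the properness of the moduli space of stable surfaces over $\mathbb Z[1/30]$*, Moduli 1 (2024).
- [BK] F. Bernasconi, J. Kollár, *Vanishing theorems for threefolds in characteristic $p>5$*, IMRN (2023).
- [BMP] B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic*, Publ. Math. IHÉS 138 (2023).
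- [CT] P. Cascini, H. Tanaka, *Relative semi-ampleness in positive characteristic*, Proc. London Math. Soc. 121 (2020).
- [CJS] V. Cossart, U. Jannsen, S. Saito, *Desingularization: Invariants and Strategy*, Lecture Notes in Math. 2270 (2020).
- [CP] V. Cossart, O. Piltant, *Resolution of singularities of arithmetical threefolds*, J. Algebra 529 (2019).
- [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [DM] P. Deligne, D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969).
- [HK] C. Hacon, S. Kovács, *On the boundedness of slc surfaces of general type*, Ann. Sc. Norm. Super. Pisa 19 (2019).
- [HHM] D. Haskell, E. Hrushovski, D. Macpherson, *Definable sets in algebraically closed valued fields: elimination of imaginaries*, J. reine angew. Math. 597 (2006).
- [Ka1] Y. Kawamata, *Semistable minimal models of threefolds in positive or mixed characteristic*, J. Algebraic Geom. 3 (1994).
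- [Ka2] Y. Kawamata, *Index 1 covers of log terminal surface singularities*, J. Algebraic Geom. 8 (1999).
- [KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339 (1973).
- [Ko1] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge (2013).
- [Ko2] J. Kollár, *Relative MMP without $\mathbb Q$-factoriality*, Electron. Res. Arch. 29 (2021).
- [KSB] J. Kollár, N. Shepherd-Barron, *Threefolds and deformations of surface singularities*, Invent. Math. 91 (1988).
- [KW] J. Kollár, J. Witaszek, *Resolution and alteration with ample exceptional divisor* (2021).
- [Ku] F.-V. Kuhlmann, *Elimination of ramification I: the generalized stability theorem*, Trans. AMS 362 (2010).
- [LM] C. Liedtke, Y. Matsumoto, *Good reduction of K3 surfaces*, Compos. Math. 154 (2018).
- [Mau] D. Maulik, *Supersingular K3 surfaces for large primes*, with an appendix by A. Snowden, Duke Math. J. 163 (2014).
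- [MN] M. Mustaţă, J. Nicaise, *Weight functions on non-archimedean analytic spaces and the Kontsevich–Soibelman skeleton*, Algebr. Geom. 2 (2015).
- [Ni] W. Nizioł, *Toric singularities: log-blow-ups and global resolutions*, J. Algebraic Geom. 15 (2006).
- [Po] Q. Posva, *Gluing theory for slc surfaces and threefolds in positive characteristic*, and *Gluing for stable families of surfaces in mixed characteristic* (2021).
- [Ro] A. Robinson, *Complete Theories*, North-Holland (1956).
- [Sa] T. Saito, *Log smooth extension of a family of curves and semi-stable reduction*, J. Algebraic Geom. 13 (2004).
- [Ta1] H. Tanaka, *Minimal models and abundance for positive characteristic log surfaces*, Nagoya Math. J. 216 (2014).
- [Ta2] H. Tanaka, *Abundance theorem for semi log canonical surfaces in positive characteristic*, Osaka J. Math. 53 (2016).
- [Te] M. Temkin, *Metrization of differential pluriforms on Berkovich analytic spaces*, in Nonarchimedean and Tropical Geometry (2016).
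- [Wi] J. Witaszek, *Relative semiampleness in mixed characteristic*, Duke Math. J. 173 (2024).
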